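\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
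\newcommand{\lnorm}[1]{[\![#1]\!]}

\begin{document}

\title{Super-positivity of quadratic twists of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A self-dual L-function is super-positive, in the sense of Yun and Zhang, if no derivative of its completion is negative at the central point. The Riemann hypothesis implies this. Goldfeld and Huang proved it unconditionally for many modular forms of growing weight or level. They used a mollified second moment, which is not available for the quadratic twists of a fixed form. We prove that for every elliptic curve over $\mathbb Q$, and for each root number, a positive proportion of the quadratic twists are super-positive. In particular, the L-functions of these twists have no real zero in the critical strip except possibly the central point. The same holds for the twists with root number $+1$ of any holomorphic newform with trivial character.
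\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic newform of even weight $\kappa$, level $N$ and trivial character, with L-function
\[
L(s,f)=\sum_{n\ge1}\frac{\lambda(n)}{n^s},\qquad |\lambda(n)|\le\tau(n).
\]
The completed function
\[
\Lambda(s,f)=\Big(\frac{\sqrt N}{2\pi}\Big)^{s-1/2}\Gamma\Big(s+\frac{\kappa-1}2\Big)L(s,f)
\]
is entire and satisfies $\Lambda(s,f)=\epsilon(f)\Lambda(1-s,f)$ with $\epsilon(f)=\pm1$. For a fundamental discriminant $d$, let $f_d$ be the newform attached to the twist of $f$ by $\chi_d=\leg d\cdot$. By \cite{BCDT}, this setting includes every elliptic curve $E/\mathbb Q$ and its quadratic twists $E_d$.

Yun and Zhang \cite{YZ} expressed the higher central derivatives of quadratic base change L-functions over function fields as self-intersection numbers. They observed that the Riemann hypothesis makes all these derivatives non-negative, and called this super-positivity. Over $\mathbb Q$, geometry and period formulas control the central value and, in weight $2$, the first derivative. No such interpretation is known for the later derivatives.

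A single L-function can be tested by locating its lowest zeros \cite{SZ,GH1}, or by checking that its theta function is positive \cite{Sar,SV}. Goldfeld and Huang proved super-positivity for infinitely many forms of level one \cite{GH1}, and for at least $12\%$ of the forms of weight $2$ and large prime level \cite{GH2}. They followed Conrey and Soundararajan \cite{CS}, who showed that a positive proportion of quadratic Dirichlet L-functions have no zero in $[0,1]$. All three proofs need an asymptotic formula for a second moment with a long mollifier.

Quadratic twists of a fixed form are out of reach of that method. There are about $X$ twists with $|d|\asymp X$, and their conductor is about $X^2$. Even without a mollifier, the second moment was evaluated only recently, by Li \cite{Li}, and with a logarithmic saving. To my knowledge it was not known that infinitely many elliptic curves over $\mathbb Q$ are super-positive, or that infinitely many are free of non-central real zeros in the critical strip.

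The aim of this paper is to prove both statements for a positive proportion of the twists of every curve. We use the definition of \cite{GH1}.

\begin{definition}\label{def}
The L-function of $f$ is \emph{super-positive} if the following hold for every $k\ge0$:
\begin{enumerate}
\item $\Lambda^{(k)}(1/2,f)\ge0$;
\item $\Lambda^{(k)}(\sigma,f)>0$ for all $\sigma>1/2$;
\item if $\Lambda^{(k)}(1/2,f)\ne0$, then $\Lambda^{(k+2)}(1/2,f)\ne0$.
\end{enumerate}
\end{definition}

Let $\Sigma$ be a finite set of places containing $\infty$ and the primes dividing $2N$. A \emph{local class} is the set of fundamental discriminants having prescribed images in $\mathbb Q_v^\times/\mathbb Q_v^{\times2}$ for all $v\in\Sigma$. The root number $\epsilon(f_d)$ is constant on a local class, and both signs occur. A ``proportion'' means a lower relative density, with discriminants ordered by $|d|$.

\begin{theorem}\label{thm:main}
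There is an absolute constant $c>0$ with the following property. For every $f$ and every local class, a proportion at least $c$ of the $d$ in the class satisfy
\[
\Lambda^{(k)}(1/2,f_d)>0\qquad\text{for all }k\ge2\text{ with }(-1)^k=\epsilon(f_d).
\]
\end{theorem}

The known signs of the central value and first derivative then give the following.

\begin{theorem}\label{thm:sp}
Suppose that $\kappa=2$, or that the local class has root number $+1$. Then $L(s,f_d)$ is super-positive for a proportion at least $c$ of the $d$ in the class.
\end{theorem}

\begin{theorem}\label{thm:ec}
Let $E/\mathbb Q$ be an elliptic curve and fix a sign. For a proportion at least $c$ of the twists $E_d$ with that root number, the Hasse--Weil L-function is super-positive and has no zero in the interval $(0,2)$ other than a possible zero at the centre $s=1$.
\end{theorem}

\begin{remark}
The order of vanishing of these twists at the centre is at most $3$. By the proof of Goldfeld's density conjecture in the preprint \cite{OA1}, it is $0$ or $1$ for almost all of them. We do not use that result. It gives no information about zeros away from the centre.
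\end{remark}

We also obtain a statement over $\mathbb Q$ about the L-functions that Yun and Zhang consider.

\begin{theorem}\label{thm:bc}
Under the assumptions of theorem \ref{thm:sp}, suppose that $L(s,f)$ is super-positive. Then so is the L-function of the base change of $f$ to $\mathbb Q(\sqrt d)$, for a proportion at least $c$ of the $d$ in the class. For example, $X_0(11)$ is super-positive over a positive proportion of quadratic fields.
\end{theorem}

\begin{remark}
The closest earlier work on this family is the preprint \cite{OA2}. For large $k$, it shows that the analytic rank of $E_d$ exceeds $k$ for only $O(X/k^2)$ of the $|d|\le X$. As in \cite{KMV}, the proof mollifies a high derivative. It cuts the series into pieces, gives the longer pieces shorter mollifiers, and shows that the first piece dominates. A similar decomposition appears in \S\ref{sec:edge}. That argument needs $k$ to be large and does not determine the signs of the low derivatives. Wei and Zhai \cite{WZ} prove that any given Taylor coefficient of $L(s,E_d)$ is non-zero for $\gg X/\log X$ twists. Section \ref{sec:tsm} adapts the methods of Heath-Brown \cite{HB}, Soundararajan \cite{So}, Soundararajan--Young \cite{SY} and Li \cite{Li}. It is included to obtain the exact estimates we need at arbitrary level.
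\end{remark}

Here is the idea of the proof. Up to a positive factor, the $k$th derivative is close to
\[
\sum_{n\le X}\frac{\lambda(n)\chi_d(n)}{\sqrt n}\,w\Big(\frac{\log n}{\log X}\Big),\qquad w(u)=(1-u)^k.
\]
After a short final range is removed, there is room only for a mollifier of length $X^\theta$ with $\theta$ tiny. This is far too short to make the sum close to a constant. We use the square of the mollifier instead as a measure on the discriminants. For this measure, the map from $w\in L^2[0,1]$ to the sum is asymptotically an isometry. In \S\ref{sec:low} we construct a quadratic form of positive mean whose positivity forces the sums with $2\le k\le40$ to share a sign. In \S\ref{sec:high} a differential equation shows that the sums with $k\ge40$ are all positive outside a small set. That set is too small to account for the mean of the quadratic form.

The constant $c$ is effective but small, and we do not compute it. For $\kappa>2$ and root number $-1$, the sign of the first derivative is left open. No computer calculation is needed.

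\section{Proof of theorems \ref{thm:sp}, \ref{thm:ec} and \ref{thm:bc}}

We assume theorem \ref{thm:main} and use the following published results for a newform $g$ with trivial character.

First, $L(1/2,g)\ge0$, by Guo \cite{Guo}. Second, if $g$ has weight $2$ and root number $-1$, then $L'(1/2,g)\ge0$. Indeed, by \cite{FH} there is a $D<0$ such that $2$ and the primes dividing the level split in $\mathbb Q(\sqrt D)$ and $L(1/2,g_D)\ne0$. This value is positive, and the Gross--Zagier formula \cite{GZ} expresses $L'(1/2,g)L(1/2,g_D)$ as a positive multiple of a N\'eron--Tate height.

The derivatives with $(-1)^k\ne\epsilon(f_d)$ vanish at $1/2$. So theorem \ref{thm:main} gives (1) and (3) of definition \ref{def}. The Taylor series at $1/2$ has infinitely many positive coefficients and no negative ones, which gives (2). This proves theorem \ref{thm:sp}.

The discriminants with a given root number form a finite union of local classes. Hence theorem \ref{thm:ec} follows from (2) and the functional equation.

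The completed L-function of the base change is a positive multiple of $\Lambda(s,f)\Lambda(s,f_d)$, and (1)--(3) are preserved under products. The form $\eta(z)^2\eta(11z)^2$ of $X_0(11)$ has root number $+1$ and is positive on the imaginary axis. Its Mellin integral therefore has positive even derivatives at the centre. This proves theorem \ref{thm:bc}. \qed

\section{Background material for the proof of theorem \ref{thm:main}}

\subsection{The family}
Enlarging $\Sigma$ splits a local class into finitely many local classes. So we may assume that $\Sigma$ contains all primes up to an absolute constant $p_0$, to be chosen in \S\ref{sec:proof}. Let $Q$ be $8$ times the product of the odd primes in $\Sigma$.

Write a discriminant in the class as $d_0d'$, where $d_0$ is the product of its prime discriminant factors at $\Sigma$. The class determines $d_0$. After replacing $f$ by $f_{d_0}$, it suffices to treat the square-free members of
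\[
\cD=\{d\in\mathbb Z:\ d\text{ has a fixed sign},\ d\bmod Q\in a\,(\mathbb Z/Q\mathbb Z)^{\times2}\},
\]
where $(a,Q)=1$ and $a\equiv1\pmod4$. For such $d$, the form $f_d$ has level $Nd^2$ and coefficients $\lambda(n)\chi_d(n)$. We keep the other members of $\cD$ until the last step, and write $\chi=\chi_d$. For $p\mid Q$, the value $\chi(p)$ does not depend on $d$.

Fix a smooth $0\le\Phi\le1$ supported in $[1,2]$ with $\int\Phi\ge1/2$. Let $\E$ and $\mathbf P$ be the mean and the probability on $\cD$ with weight $\Phi(|d|/X)$. Throughout, $X$ is large in terms of $f$, $\cD$ and all fixed parameters. Implied constants may depend on $f$ and $\cD$ unless they are called absolute.

Put $\cL=\log X$ and $u_n=(\log n)/\cL$. For $|e|\le1$ write $L(s,f)^e=\sum c_e(n)n^{-s}$, so that $|c_e(n)|\le\tau(n)$. Write also $-L'/L(s,f)=\sum\Lambda_f(l)l^{-s}$. For functions on $[0,\infty)$ and $[0,\infty)^2$ define
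\begin{gather*}
S_e[w]=\sum_n\frac{c_e(n)\chi(n)}{\sqrt n}w(u_n),\qquad S[w]=S_1[w],\qquad
\varpi[g]=\sum_l\frac{\Lambda_f(l)\chi(l)}{\cL\sqrt l}g(u_l),\\
Z[W]=\sum_{n,l}\frac{\lambda(n)\Lambda_f(l)\chi(nl)}{\cL\sqrt{nl}}W(u_n,u_l).
\end{gather*}
Since $\lambda\log=\lambda*\Lambda_f$, we have
\begin{equation}\label{eq:conv}
S[u\,w(u)]=Z[w(u+t)].
\end{equation}
We write $\|w\|_*$ for the largest supremum of the derivatives of $w$ of order at most $m$, where $m$ is a large absolute constant. For $W(u,t)$, only derivatives in $u$ are counted.

\subsection{The symmetric square}
The function $L(s,\sym^2f)$ is entire and does not vanish on $\Re s\ge1$. In that half-plane it and its reciprocal are $O((2+|\Im s|)^\ve)$; see \cite[Ch.~5]{IK}. Put
\[
\Xi(s_1,s_2)=\zeta(s_1+s_2)L(s_1+s_2,\sym^2f)L(2s_1,\sym^2f)L(2s_2,\sym^2f).
\]
For $\Re s_1,\Re s_2\ge1/2$, both $1/\Xi$ and $\min(1,|s_1+s_2-1|)\,\Xi$ are $O(1+|\Im s_1|+|\Im s_2|)$. We also have
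\begin{equation}\label{eq:RS}
\sum_p\frac{\lambda(p)^2}{p^{1+s}}=\log\frac1s+\text{const}+o(1)\quad(s\to0,\ \Re s>0),\qquad
\sum_{p\le y}\frac{\lambda(p)^2\log p}p\sim\log y.
\end{equation}

\subsection{The Poisson summation formula}
For odd $n$ put
\[
G_h(n)=\Big(\frac{1-i}2+\leg{-1}n\frac{1+i}2\Big)\sum_{b\bmod n}\leg bn e^{2\pi ibh/n}.
\]
By \cite[Lemma 2.3]{So}, this is multiplicative in $n$. If $p^\alpha\|h\neq0$, then
\begin{equation}\label{eq:gauss}
G_h(p^\beta)=\begin{cases}
p^{\beta}-p^{\beta-1}&\text{if }0<\beta\le\alpha\text{ and }\beta\text{ is even},\\
-p^\alpha&\text{if }\beta=\alpha+1\text{ is even},\\
\leg{hp^{-\alpha}}p p^{\alpha+1/2}&\text{if }\beta=\alpha+1\text{ is odd},\\
0&\text{for all other }\beta\ge1.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:poisson}
Let $\Psi$ be a Schwartz function, $\nu$ a real character of modulus $Q_\nu\in\{1,Q\}$, and $(n,Q)=1$. There is a non-zero integer $Q'=Q'(\nu)$, and there are numbers $|b_\pm(h)|\le1$ independent of $n$, such that
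\[
\sum_{d\in\mathbb Z}\Psi\Big(\frac dX\Big)\nu(d)\leg dn
=X\hat\Psi(0)\,\mathfrak m+\frac Xn\sum_{h\ne0}\sum_\pm b_\pm(h)G_{\pm hQ'}(n)\,\hat\Psi\Big(\frac{hX}{Q_\nu n}\Big).
\]
Here $\mathfrak m$ is the mean of $\nu(d)\leg dn$ over a period.
\end{lemma}

\begin{proof}
Apply Poisson summation modulo $Q_\nu n$. The Gauss sum is the product of a Gauss sum for $\nu$, of $\frac{1+i}2G_h(n)+\frac{1-i}2G_{-h}(n)$, and of $\nu(n)\leg{Q_\nu}n$. The last factor equals $\leg{Q'}n$ for some $Q'$ composed of primes dividing $Q$. Finally $\leg{Q'}nG_h(n)=G_{hQ'}(n)$.
\end{proof}

\subsection{A formula for the central derivatives}
Put $q=|d|\sqrt N/2\pi$. Let $\rho$ be the probability density of $r=\log(qx/X)$ when $x>0$ has density $x^{\kappa/2-1}e^{-x}/\Gamma(\kappa/2)$. The function $\rho$ and its derivatives are $O(e^r)$ for $r<0$ and $O(\exp(-e^{r/2}))$ for $r>0$. For $k\ge2$ define
\[
W_k(u)=\int\rho(r)\Big(1-u+\frac r\cL\Big)_+^k\,dr,\qquad J_k=S[W_k],\qquad
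\gamma(z)=\Big(\frac qX\Big)^{z/\cL}\frac{\Gamma(\kappa/2+z/\cL)}{\Gamma(\kappa/2)}.
\]
Define also the complex measure
\[
d\mu_k(s)=\frac{k!\,e^k}{2\pi k^k}\,\frac{e^{iks}}{(1+is)^{k+1}}\,ds\qquad(s\in\mathbb R).
\]
Laplace inversion on the line $z=k(1+is)$ gives, for all real $u$,
\begin{equation}\label{eq:laplace}
(1-u)_+^k=\int e^{-zu}\,d\mu_k(s),\qquad W_k(u)=\int\gamma(z)e^{-zu}\,d\mu_k(s).
\end{equation}

\begin{lemma}\label{lem:der}
If $d\in\cD$ is square-free and $(-1)^k=\epsilon(f_d)$, then
\[
\Lambda^{(k)}(1/2,f_d)=2\Gamma(\kappa/2)\cL^kJ_k.
\]
For $X\le|d|\le2X$ and $k\ge20\cL$ we have $J_k>0$.
\end{lemma}

\begin{proof}
By Cauchy's formula and the functional equation, the derivative equals
\[
\frac{2\,k!}{2\pi i}\int_{(2)}\Lambda(1/2+s,f_d)\,\frac{ds}{s^{k+1}}.
\]
Expanding the Dirichlet series and putting $s=z/\cL$ gives the formula.

Next, $\cL^kJ_k$ is the mean over $x$ of $\sum_n\lambda(n)\chi(n)n^{-1/2}(\log(qx/n))_+^k$. If $0<\log qx\le k/4$, then $(\log(qx/n))_+^k\le n^{-4}(\log qx)^k$, so the sum is at least $\frac12(\log qx)^k$. The range $1\le x\le2$ thus contributes $\gg1$. If $\log qx>k/4$, then $x\ge e^{k/6}\ge q^2$ and the sum is $O(x^2(2\log x)^{6\log x})$. This range contributes $o(1)$.
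\end{proof}

From now on $2\le k\le20\cL$. We record two bounds. If $\cL^{-9/10}\le1-u\le1$, then
\begin{equation}\label{eq:W1}
W_k^{(j)}(u)\ll_j\Big(\frac k{1-u}\Big)^j\big(1.01(1-u)\big)^k,
\end{equation}
with an absolute constant. If $\delta\ge\cL^{-9/10}$ and $y=\cL(u-1)\ge-2\delta\cL$, then
\begin{equation}\label{eq:W2}
\partial_y^jW_k\ll_j(3\delta)^k\min(1,e^{-y}).
\end{equation}
In both cases $r>\cL^{1/20}$ contributes negligibly. For \eqref{eq:W1} with $j\le k$, differentiate the power. For $j>k$, the derivative is $\pm k!\,\cL^{j-k}\rho^{(j-k-1)}(\cL(u-1))$, which is negligible. For \eqref{eq:W2}, move the derivatives onto $\rho$. We also note that for fixed $k$, $W_k(u)$ tends to $(1-u)^k$ with all derivatives on compact subsets of $u<1$.

The functions $W_k$ and $\gamma$ depend on $d$ only through $v=\log(|d|/X)\in[0,\log2]$. We have $\partial_vW_k=-W_k'/\cL$ and $\partial_v\gamma=z\gamma/\cL$. For a weight $w_v$ built from them,
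\[
|S[w_v]|\le|S[w_0]|+\int_0^{\log2}|S[\partial_vw_v]|\,dv.
\]
So the mean square bounds below apply to such weights, and for fixed $k$ the integral makes no contribution in the limit. We use this without further comment.

\section{The twisted second moment below the square root of the conductor}\label{sec:tsm}

In this section $T=1+|t|$, and $\sum^\flat$ runs over square-free integers of either sign. Put
\[
L_d(s)=\sum_{(n,Q)=1}\frac{\lambda(n)}{n^s}\leg dn,\qquad
\cS_d(V,Y,t)=\sum_{(n,Q)=1}\frac{\lambda(n)}{n^{1/2+it}}\leg dnV\Big(\frac nY\Big).
\]

\subsection{The off-diagonal terms}

\begin{lemma}\label{lem:off}
Let $\fh$ be non-decreasing with $\fh(xK)\le2x^3\fh(K)$ for $x,K\ge1$. Suppose that
\begin{equation}\label{eq:hyp}
\sideset{}{^\flat}\sum_{|h|\le K}|L_h(1/2+it)|^2\le K\fh(K)T^5\qquad(K\ge1,\ t\in\mathbb R).
\end{equation}
Let $V_1,V_2$ be smooth and supported in $[1/2,2]$, and let $(\ell,Q)=1$. For any $X>0$, the terms $h\ne0$ of lemma \ref{lem:poisson} contribute to
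\[
\sum_d\Psi(d/X)\nu(d)\leg d\ell\cS_d(V_1,Y_1,t)\cS_d(V_2,Y_2,-t)
\]
an amount
\[
\ll\|V_1\|_*\|V_2\|_*(Y_1Y_2)^{1/2}\ell^{1/2+\ve}\,T^6\,\fh(1+Y_1Y_2\ell/X).
\]
The implied constant does not depend on $\fh$.
\end{lemma}

\begin{proof}
Put $K=Y_1Y_2\ell/X$. Write $\pm hQ'=h'=h_1h_2^2$ with $h_1$ square-free. By Mellin inversion in $n_1/Y_1$ and $n_2/Y_2$, this frequency contributes $X(Y_1Y_2\ell)^{-1/2}$ times an integral of
\[
H(s_1,s_2)=\sum_{(n_1n_2,Q)=1}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{s_1}n_2^{s_2}}\frac{G_{h'}(n_1n_2\ell)}{\sqrt{n_1n_2\ell}}
\]
at $s_1=1/2+it+w_1$, $s_2=1/2-it+w_2$. The kernel is entire and decays rapidly on vertical lines. On $\Re w_1=\Re w_2=0$ it is
\[
\ll\|V_1\|_*\|V_2\|_*(1+|h'|/K)^{-10}(1+|w_1|)^{-10}(1+|w_2|)^{-10}.
\]

Let $\Re s_i\ge1/2$ and $x_i=p^{-s_i}$. If $p\nmid Q\ell h'$, then by \eqref{eq:gauss} the Euler factor of $H$ is $1+\lambda(p)\leg{h_1}p(x_1+x_2)$. If $p\nmid Q\ell$ and $p\|h'$, it is
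\[
1-\lambda(p^2)(x_1^2+x_2^2)-\lambda(p)^2x_1x_2.
\]
In both cases it agrees with the factor of $L_{h_1}(s_1)L_{h_1}(s_2)/\Xi(s_1,s_2)$ up to $O(p^{-3/2})$.

For the remaining $p\nmid Q$, let $p^\alpha\|h'$. Then $|G_{h'}(p^\beta)|p^{-\beta/2}\le p^{\min(\beta/2,\lfloor\alpha/2\rfloor)}$, and $G_{h'}(p^\beta)=0$ for $\beta>\alpha+1$. So the factor is $\ll(\alpha+2)^4$ times the $p$-part of $(h_2,\ell)$. Hence $H$ continues to $\Re s_i\ge1/2$, where
\[
H(s_1,s_2)\ll(h_2\ell)^\ve(h_2,\ell)\,|L_{h_1}(s_1)L_{h_1}(s_2)|\,(1+|\Im s_1|+|\Im s_2|).
\]
Move the contours to $\Re w_i=0$. By Cauchy's inequality and \eqref{eq:hyp}, the sum over $h_1$ and the integrals give
\[
O\big(\|V_1\|_*\|V_2\|_*(h_2\ell)^\ve(h_2,\ell)\,Kh_2^{-2}\,\fh(1+K)T^6\big).
\]
Since $\sum_{h_2}(h_2,\ell)h_2^{\ve-2}\ll\ell^\ve$, the lemma follows.
\end{proof}

\subsection{An upper bound on the critical line}
The next proof uses Li's device of multiplying the discriminant by the square of a prime \cite{Li}.

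\begin{proposition}\label{prop:second}
The bound \eqref{eq:hyp} holds with $\fh(K)\ll\log2K$.
\end{proposition}

\begin{proof}
Fix $K_0\ge1$. Let $C_0$ be the least constant for which \eqref{eq:hyp} holds with
\[
\fh(K)=C_0\log(2K)(1+K/K_0)^2.
\]
It is finite by the convexity bound. We show that $C_0\ll1$ uniformly in $K_0$.

Let $K/2<|h|\le K$ with $h$ square-free. Let $g$ be the twist of $f$ by the character of $\mathbb Q(\sqrt h)$. Its level $N_g$ is $\asymp h^2$, and $|L_h(s)|\asymp|L(s,g)|$ for $s=1/2+it$. The approximate functional equation \cite[Theorem 5.3]{IK} gives $|L(s,g)|\le2|I|$, where
\[
I=\frac1{2\pi i}\int_{(2)}L(s+w,g)\gamma_t(w)e^{w^2}\frac{dw}w,\qquad
\gamma_t(w)=\Big(\frac{\sqrt{N_g}}{2\pi}\Big)^w\frac{\Gamma(\kappa/2+it+w)}{\Gamma(\kappa/2+it)}.
\]
Equivalently,
\[
I=\int_0^\infty\sum_n\frac{\lambda_g(n)}{n^s}e^{-n/Y}\,\mathcal K(Y)\frac{dY}Y,\qquad
\mathcal K(Y)=\frac1{2\pi i}\int_{(2)}\frac{\gamma_t(w)e^{w^2}}{\Gamma(w+1)Y^w}\,dw.
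\]
Shifting the last contour gives $\mathcal K(Y)\ll\sigma(Y/KT)$, where $\sigma(y)=\min(y^{1/4},y^{-10})$.

For a prime $p$, factor out the part $b$ of $n$ composed of primes dividing $Qp$. We have $\sigma(by)\le b^{1/4}\sigma(y)$ and $\sum_b\tau(b)b^{-1/4}\ll1$. Thus, with $V(x)=e^{-x}$,
\[
|L_h(s)|^2\ll\int_0^\infty|\cS_{hp^2}(V,Y,t)|^2\sigma\Big(\frac Y{KT}\Big)\frac{dY}Y.
\]
Average over $R<p\le2R$, where $R=R_0T^3$ and $R_0$ is large. The integers $hp^2$ are distinct and at most $X'=4KR^2$ in size. Hence
\[
\sideset{}{^\flat}\sum_{K/2<|h|\le K}|L_h(s)|^2\ll\frac{\log R}R\int_0^\infty\sum_{d\in\mathbb Z}e^{-(d/X')^2}|\cS_d(V,Y,t)|^2\sigma\Big(\frac Y{KT}\Big)\frac{dY}Y.
\]

Apply lemma \ref{lem:poisson} with $Q_\nu=1$. The Dirichlet series of the main term, in which $n_1n_2$ is a square, is $\Xi$ times a bounded function. Integrating it against $\Gamma(w_1)\Gamma(w_2)Y^{w_1+w_2}$ on $\Re w_i=1/\log(2+Y)$ shows that the main term is $O(X'T\log(2+Y))$. Here we use the convergence of
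\[
\iint\frac{dy_1\,dy_2}{(1+|y_1|)(1+|y_2|)(1+|y_1+y_2|)}.
\]
By a dyadic partition and lemma \ref{lem:off}, the other terms give $O(YT^6\fh(1+Y^2/X'))$. After integration over $Y$, the sum over $h$ is therefore
\[
\ll\frac{\log R}R\Big(KR^2T\log(2KT)+KT^7\fh(K)\Big).
\]
If $R_0$ is a large enough constant, this is at most $KT^5\big(C\log2K+\fh(K)/4\big)$, with $C$ independent of $K_0$. Summing over dyadic ranges gives $C_0\le2C+C_0/2$. Now let $K_0\to\infty$.
\end{proof}

\subsection{Comparison with a random character}
Let $\E_0$ be the mean in the following model. The function $\chi$ is completely multiplicative, and $\chi(p)$ has its fixed value for $p\mid Q$. For $p\nmid Q$, the $\chi(p)$ are independent, vanish with probability $1/p$, and are otherwise $\pm1$ with equal probability.

\begin{theorem}\label{thm:compare}
Let $w_i$ be smooth and supported in $u\le b_i\le1$, and let $\ell\le X^2$. Then
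\[
(\E-\E_0)\big(\chi(\ell)S[w_1]S[w_2]\big)\ll\|w_1\|_*\|w_2\|_*\,\cL\,X^{(b_1+b_2)/2-1}\ell^{1/2+\ve}.
\]
\end{theorem}

\begin{proof}
Detect $\cD$ by the real characters modulo $Q$. Factor out the parts $b$ of the two summation variables composed of primes dividing $Q$; the sum of $\tau(b)b^{-1/2}$ converges. The corresponding part of $\ell$ gives a fixed sign. Make smooth dyadic partitions and apply lemma \ref{lem:poisson}. The main terms give $\E_0$. Lemma \ref{lem:off} and proposition \ref{prop:second} bound the rest.
\end{proof}

Consequently, suppose that $S[w_1]S[w_2]$ is multiplied by further sums $S_e$ or $\varpi$, with bounded weights and total length $X^b$. Replacing $\E$ by $\E_0$ then costs
\begin{equation}\label{eq:length}
O\big(\|w_1\|_*\|w_2\|_*\,\cL^{O(1)}X^{(b_1+b_2)/2+(1+\ve)b-1}\big).
\end{equation}
The same applies to $Z[W]$, one prime power at a time. Products with no factor $S$ are covered by taking $w_i$ supported in $u<(\log2)/\cL$.

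\section{Mollification}

\subsection{Mean values in the model}
Extend each weight $w$ to a smooth compactly supported function on $\mathbb R$, and put $\tilde w(z)=\int w(u)e^{zu}du$. Let $L_p(s,\chi)$ be the Euler factor of $\sum\lambda(n)\chi(n)n^{-s}$. By Fourier inversion, $\E_0\prod_iS_{e_i}[w_i]$ is the integral of $\prod_i\tilde w_i(z_i)/2\pi i$, over any lines $\Re z_i>0$, against
\[
\cZ(z)=\prod_p\E_0\prod_iL_p(1/2+z_i/\cL,\chi)^{e_i}.
\]
Let $\cZ(z;g_1,g_2)$ be the absolutely convergent series obtained by inserting $\varpi[g_1]\varpi[g_2]$ in the mean. Here $|g_j|\le1$, and $g_j$ is piecewise continuous and supported in $[0,t_j]\subset[0,1]$. Put
\[
\mathfrak n=\sum_ie_i,\qquad \cR(z)=\prod_{i<j}(z_i+z_j)^{-e_ie_j}\prod_i(2z_i)^{-e_i(e_i-1)/2}.
\]

\begin{lemma}\label{lem:model}
For $\Re z_i\ge1$, both $\cZ(z)$ and $\cZ(z;g_1,g_2)$ are $O(\cL^{O(1)})$. If also $|z_i|\le\cL^{19/20}$, then uniformly
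\[
\cZ(z)=(C+o(1))\cL^{\mathfrak n(\mathfrak n-1)/2}\cR(z),
\]
where $C=1$ if $\mathfrak n=0$. In that case $\cZ(z;g_1,g_2)\ll t_1t_2|\cR(z)|$ in the same range. For fixed $z,g_1,g_2$, it tends to
\[
\cR(z)\Big(\mathfrak a(g_1)\mathfrak a(g_2)+\int_0^\infty t\,g_1(t)g_2(t)\,dt\Big),\qquad
\mathfrak a(g)=\int_0^\infty g(t)\Big(\sum_ie_ie^{-z_it}-\frac12\Big)dt.
\]
\end{lemma}

\begin{proof}
With $x_i=p^{-z_i/\cL}$, the factor of $\cZ$ at $p\nmid Q$ is
\[
1+\frac{\lambda(p)^2(\sum e_ix_i)^2+(\lambda(p)^2-2)\sum e_ix_i^2}{2p}+O(p^{-3/2}).
\]
So $\cZ$ is the exponential of the sum of the middle terms, times a bounded continuous function of $z/\cL$. If $\mathfrak n=0$, this function is $1$ at the origin. Now apply \eqref{eq:RS} and its analogue for $\sum p^{-1-s}$. Their constant terms enter multiplied by $\mathfrak n^2$ or $\mathfrak n$. This proves the assertions about $\cZ(z)$. The crude bound for $\cZ(z;g_1,g_2)$ follows by taking absolute values.

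If $\mathfrak n=0$, every local factor is $1+o(1)$ in the stated range. Dividing by these factors, we may view $\cZ(z;g_1,g_2)/\cZ(z)$ as a mean for a complex product measure. The part of $\varpi[g]$ coming from the powers of $p$ has mean
\[
\frac{\log p}{p\cL}\Big(\lambda(p)^2g(u_p)\sum_ie_ix_i+(\lambda(p)^2-2)g(2u_p)+O(p^{-1/2})\Big).
\]
The two parts belonging to $p$ have covariance
\[
\frac{(\log p)^2}{p\cL^2}\big(\lambda(p)^2g_1(u_p)g_2(u_p)+O(p^{-1/2})\big).
\]
Sum over $p$ using \eqref{eq:RS}, and note that $\varpi[g_j]=0$ unless $t_j\gg1/\cL$.
\end{proof}

For a weight $g(u/\vartheta)$ we always integrate on $\Re z=1/\vartheta$. Every weight to which we apply Fourier inversion is smooth on a scale $\gg\cL^{-9/10}$. Thus $|z_i|>\cL^{19/20}$ contributes negligibly, and for $\mathfrak n=0$ we may replace $\cZ$ by $(1+o(1))\cR$. This is the source of the absolute constants below.

\subsection{The mollifier and the limiting norm}
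Fix a real smooth function $P$ supported in $[-1,1]$ with $P(0)=1$. Let $\eta>0$ be a small absolute constant, and let $0<\theta\le\eta/100$. Define
\[
M=2\sqrt\theta\Big(\int_0^\infty P'(u)^2du\Big)^{-1/2}S_{-1}[P(u/\theta)].
\]
For a function $Y$ of $d$, put
\[
\|Y\|=\E(M^2|Y|^2)^{1/2},\qquad
\lnorm Y=\limsup_{\theta\to0}\ \sup_{f,\cD}\ \limsup_{X\to\infty}\|Y\|.
\]
The symbol $\lim$ will mean $X\to\infty$ followed by $\theta\to0$. For a function of $(u_1,u_2)$, let
\[
\mathsf T_tY(u_1,u_2)=Y(u_1+t,u_2)+Y(u_1,u_2+t)-\tfrac12Y(u_1,u_2).
\]

\begin{proposition}\label{prop:norm}
Let $w$ be smooth and supported in $[0,1-\eta]$. Let $W(u,t)$ be supported in $[0,0.33]\times[0,t_0]$ with $t_0\le0.33$, smooth in $u$ and piecewise continuous in $t$. Then $\|S[w]\|\ll\|w\|_*$ and $\|Z[W]\|\ll t_0\|W\|_*$, uniformly in $\theta$. Moreover
\begin{align}
\lim\|S[w]\|^2&=\int_0^\infty|w(u)|^2du,\label{eq:iso}\\
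\lim\|Z[W]\|^2&=\int_0^\infty\!\Big(\iint\mathsf T_t\mathsf T_{t'}\big[W(\cdot,t)\overline{W(\cdot,t')}\big](u,u)\,dt\,dt'+\int t|W(u,t)|^2dt\Big)du.\label{eq:isoZ}
\end{align}
For fixed $\theta$, the limits as $X\to\infty$ do not depend on $f$ or $\cD$.
\end{proposition}

\begin{proof}
The error \eqref{eq:length} is a negative power of $X$, since $2\theta<\eta$ and $0.99+2\theta<1$. Give the two copies of $M$ the variables $\sigma_1/\theta$ and $\sigma_2/\theta$. For exponents $(1,1,-1,-1)$,
\begin{equation}\label{eq:kernel}
\theta\,\cR(z_1,z_2,\sigma_1/\theta,\sigma_2/\theta)=\frac{\prod_{i,j}(\theta z_i+\sigma_j)}{4\sigma_1\sigma_2(\sigma_1+\sigma_2)(z_1+z_2)}
\ \longrightarrow\ \frac{\sigma_1\sigma_2}{4(\sigma_1+\sigma_2)}\cdot\frac1{z_1+z_2}
\end{equation}
as $\theta\to0$. The first factor integrates to $\frac14\int_0^\infty P'^2$ and the second to $\int_0^\infty|w|^2$. This gives \eqref{eq:iso}.

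For $Z[W]$, apply Fourier inversion in $u$ only and use the last part of lemma \ref{lem:model}. The terms $e^{-\sigma_jt/\theta}$ disappear as $\theta\to0$. Multiplication by $e^{-z_1t}+e^{-z_2t}-\frac12$ corresponds to $\mathsf T_t$, which gives \eqref{eq:isoZ}. The upper bounds come from the same integrals.
\end{proof}

Fix a smooth $0\le\psi\le1$ that equals $1$ on $[0,0.32]$ and vanishes from $0.33$ onwards. The sum against which all others will be measured is
\[
B=S[\psi(u)e^{-40u}].
\]
By \eqref{eq:length} with $b_1=b_2=0.33$ and $b=0.66+4\theta$, and by lemma \ref{lem:model},
\begin{equation}\label{eq:fourth}
\E(MB)^4\le C(\theta),
\end{equation}
where $C(\theta)$ depends only on $\theta$.

\subsection{The terms near the square root of the conductor}\label{sec:edge}
Fix a smooth $0\le\omega_0\le1$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put $\omega_\delta(u)=\omega_0((1-u)/\delta)$ and $\omega=\omega_\eta$. Choose $\delta_*=\eta2^{-j}$ in the interval $[100\cL^{-9/10},200\cL^{-9/10})$. Define
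\begin{gather*}
J_k^*=S[W_k\omega_{\delta_*}],\qquad
I_k=\begin{cases}S[(1-u)^k\omega]&(k\le40),\\ S[W_k\omega]&(k>40),\end{cases}\\
\cT=\sum_{2\le k\le20\cL}2^k|J_k^*-I_k|,\qquad \cT_*=\sum_{2\le k\le20\cL}2^k|J_k-J_k^*|.
\end{gather*}

\begin{proposition}\label{prop:edge}
We have $\E(M^2|B|\cT)\ll\eta^{1/3}$ with an absolute constant. Outside a set of probability $o(1)$, every square-free $d$ satisfies $|M|\cT_*\le\cL^{-1/20}$.
\end{proposition}

\begin{proof}
Fix a smooth $g$ that equals $1$ on $[0,1]$ and vanishes beyond $2$, and put $g_\tau(u)=e^{2\pi i\tau u}g(u)$. Since $P(u+v)=\int\hat P(\tau)g_\tau(u)g_\tau(v)\,d\tau$ for $u,v\ge0$, we have
\begin{equation}\label{eq:split}
S_{e+e'}[P(u/\vartheta)]=\int\hat P(\tau)\,S_e[g_\tau(u/\vartheta)]\,S_{e'}[g_\tau(u/\vartheta)]\,d\tau.
\end{equation}
For $e'=-e$, the left side equals $1$.

For $\delta=\eta,\eta/2,\dots,2\delta_*$, put $T_{k,\delta}=S[W_k(\omega_{\delta/2}-\omega_\delta)]$. The weight is supported in $\delta/2\le1-u\le2\delta$. By \eqref{eq:W1}, its transform on $\Re z=1$ is $\ll k^m(3\delta)^k\delta(1+\delta|z|)^{-m}$.

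Let $\cL^{-9/10}\le\vartheta\le\delta/100$. Integrating the absolute value of the kernel in \eqref{eq:kernel}, with $\vartheta$ in place of $\theta$, gives
\begin{equation}\label{eq:piece}
\E\big|T_{k,\delta}S_{-1}[g_\tau(u/\vartheta)]\big|^2\ll(1+|\tau|)^{2m}k^{2m}(3\delta)^{2k}\,\frac{\delta\log(1/\delta)}\vartheta.
\end{equation}
The error \eqref{eq:length} is negligible here, because $X^{-\delta/3}\le\exp(-\cL^{1/10})$. The same bound holds with $P$ in place of $g_\tau$. So if $\delta\ge100\theta$, Cauchy's inequality gives
\[
\E(M^2|BT_{k,\delta}|)\ll k^m(3\delta)^k.
\]

If $\delta<100\theta$, take $\vartheta=\delta/100$. Insert \eqref{eq:split} with $e=-1$ and $e'=1$, and apply Cauchy's inequality. One factor is \eqref{eq:piece}. The other is
\[
\E\big|M^2B\,S_1[g_\tau(u/\vartheta)]\big|^2\ll(1+|\tau|)^{2m}\theta^4\vartheta^{-3}.
\]
To check this, note that $\cR$ now has two variables of size $1$, four of size $1/\theta$ and two of size $1/\vartheta$, with exponents $1$, $-1$ and $1$. The factors involving only the first six variables give $\theta^{6+4-8}$. The remaining factors give $\vartheta^{1+4-8}$, and the normalization of $M$ gives $\theta^2$.

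In both cases, therefore,
\[
\E(M^2|BT_{k,\delta}|)\ll k^m(3\delta)^k\delta^{-3/2}\log(1/\delta)
\]
with an absolute constant. Multiplying by $2^k$ and summing over $k\ge2$ and $\delta$ gives $O(\eta^{1/3})$. For $k\le40$ we also have $\|S[W_k\omega]-I_k\|=o(1)$. This proves the first claim.

For the second claim, \eqref{eq:W2} and Mellin inversion give, for square-free $d$,
\[
J_k-J_k^*\ll(3\delta_*)^k\delta_*\cL\int|L(1/2+it,f_d)|\,(1+|t|)^{-10}dt.
\]
By proposition \ref{prop:second}, $\E(\mu^2(d)\cT_*^2)\ll\delta_*^6\cL^3\ll\cL^{-2.4}$. On the other hand, \eqref{eq:split} with $e=e'=-1/2$ and lemma \ref{lem:model} with $\mathfrak n=-1$ give $\E|M|\ll\cL$. Thus $\cT_*\le\cL^{-1.1}$ and $|M|\le\cL^{1.05}$ outside a set of probability $o(1)$.
\end{proof}

\section{The derivatives of high order}\label{sec:high}

\begin{theorem}\label{thm:high}
There is a set $\cB\subset\cD$ with $\sqrt{80}\,\lnorm{B\one_\cB}\le1/5$ such that, outside $\cB$, we have $B>0$ and
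\[
I_k\ge0.06\,e^{-0.16(k-40)}B\qquad(40\le k\le20\cL).
\]
\end{theorem}

The proof, given at the end of this section, is based on the entire functions
\[
A(z)=S[\psi(u)e^{-zu}],\qquad\Pi(z)=\varpi[\psi(t)e^{-zt}],\qquad D(z)=A'(z)+\Pi(z)A(z).
\]
They are real on the real axis. We have $A(40)=B$, and $A(x)\to1$ as $x\to\infty$. We write $x=\Re z$.

By Stirling's formula, $|d\mu_k|\le1.003\sqrt{k/2\pi}\,(1+s^2)^{-(k+1)/2}ds$ for $k\ge40$. Put $y=s\sqrt k$. Since $\log(1+s^2)\ge0.792s^2$ for $|s|\le3/4$, we get
\begin{equation}\label{eq:mu1}
|d\mu_k|\le\frac{1.003}{\sqrt{2\pi}}\,e^{-0.396y^2}dy\qquad(|s|\le3/4).
\end{equation}
Inserting the factor $4|s|/3\ge1$ in the remaining range gives
\begin{equation}\label{eq:mu2}
\int_{|s|>3/4}|d\mu_k|\le1.003\sqrt{\frac k{2\pi}}\cdot\frac83\cdot\frac{0.8^{k-1}}{k-1}\le2.9\cdot10^{-5}\cdot0.8^{k-40}.
\end{equation}
With $z=k(1+is)$, put
\[
C_k=\int_{|s|\le3/4}\gamma(z)A(z)\,d\mu_k(s),\qquad \varphi(t)=\varpi[\psi\one_{[0,t]}].
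\]
The number $C_k$ is real. Three non-negative quantities control the argument:
\begin{gather*}
H^2=\frac{16}{27}\int_0^\infty\frac{\varphi(t)^2}{t^2}e^{-20t}dt,\qquad
U=\sum_{40\le k\le20\cL}e^{0.16(k-40)}|I_k-C_k|,\\
\Delta^2=\frac{e^{1/2}}\pi\iint_{x\ge39,\ |\Im z|\le x}|D(z)|^2e^{(x-40)/2}\,dx\,d(\Im z).
\end{gather*}

\begin{lemma}\label{lem:HDU}
We have
\[
80\lnorm{BH}^2\le0.0374,\qquad\sqrt{80}\,\lnorm\Delta\le2.5\cdot10^{-4},\qquad\sqrt{80}\,\lnorm U\le5\cdot10^{-4}.
\]
\end{lemma}

\begin{proof}
In each case, the upper bounds in proposition \ref{prop:norm} allow us to pass to both limits under the integral or sum, by dominated convergence.

We have $B\varphi(t_0)=Z[\psi(u)e^{-40u}g(t)]$ with $0\le g\le\one_{[0,t_0]}$. If $\psi(u)$ were absent, \eqref{eq:isoZ} would equal
\[
\frac1{80}\Big(\Big(\int g(t)\big(2e^{-40t}-\tfrac12\big)dt\Big)^2+\int tg(t)^2dt\Big).
\]
Restoring $\psi(u)$ adds at most $\frac1{40}e^{-12.8}(5t_0/2)^2\le10^{-4}t_0^2/80$. By Cauchy's inequality,
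\[
80\lim\|B\varphi(t_0)\|^2\le t_0\int_0^{t_0}\big(4e^{-80t}-2e^{-40t}+\tfrac14\big)dt+\big(\tfrac12+10^{-4}\big)t_0^2.
\]
Now use $\int_0^\infty(1-e^{-bt})e^{-20t}\,dt/t=\log(1+b/20)$. This gives
\[
80\lnorm{BH}^2\le\frac{16}{27}\cdot\frac1{20}\Big(\log\frac53+\frac34+10^{-4}\Big)<0.0374.
\]

By \eqref{eq:conv}, $D(z)=Z[W]$ with
\[
W(u,t)=e^{-z(u+t)}\big(\psi(u)\psi(t)-\psi(u+t)\big).
\]
This vanishes for $u+t\le0.32$, so $|W|\le e^{-0.32(x-5)}e^{-5(u+t)}$. Taking absolute values in \eqref{eq:isoZ},
\[
\lim\|D(z)\|^2\le e^{-0.64(x-5)}\cdot\frac1{10}\Big(\Big(\frac3{10}\Big)^2+\frac1{100}\Big)\le0.246\,e^{-0.64x}.
\]
Hence
\[
\lnorm\Delta^2\le\frac{e^{1/2}}\pi\cdot0.246\,e^{-25.6}\int_{39}^\infty2x\,e^{-0.14(x-40)}dx\le100\,e^{-25.6},
\]
which gives the second bound.

Finally, $I_k-C_k=S[R_k]$. By \eqref{eq:laplace},
\[
R_k=W_k(\omega-\psi)+\psi\int_{|s|>3/4}\gamma(z)e^{-zu}d\mu_k(s),
\]
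with the extra term $((1-u)^{40}-W_{40})\omega$ when $k=40$. We have $|\gamma(z)|\le\gamma(k)\ll1$ and $\|R_k\|_*\ll_\eta k^{m+1}0.8^k$. For fixed $k$, the weight $R_k$ converges smoothly as $X\to\infty$, and $\gamma(z)\to1$. By \eqref{eq:iso} and \eqref{eq:mu2},
\[
\lim\|S[R_k]\|\le\frac{0.68^k+2.9\cdot10^{-5}\cdot0.8^{k-40}}{\sqrt{2k}}\le\frac{3\cdot10^{-5}\cdot0.8^{k-40}}{\sqrt{80}}.
\]
Since $\sum_{j\ge0}(0.8e^{0.16})^j<16.4$, the third bound follows.
\end{proof}

\begin{lemma}\label{lem:ode}
Suppose that $B\ne0$, $H\le1$ and $\Delta\le|B|/200$. Then $B>0$, and
\[
C_k\ge0.16\,e^{-0.16(k-40)}B\qquad(40\le k\le20\cL).
\]
\end{lemma}

\begin{proof}
We have $\Pi(z)=z\int_0^\infty e^{-zt}\varphi(t)\,dt$. For real $x\ge40$ we have $2x-20\ge3x/2$, so Cauchy's inequality gives
\begin{align*}
|\Pi(x)|^2&\le\frac{27}{16}x^2\int_0^\infty t^2e^{-3xt/2}dt=\frac1x,\\
|\Pi'(x+ixs)|^2&\le\frac{27}{16}\int_0^\infty|1-(1+is)xt|^2t^2e^{-3xt/2}dt=\frac{7+16s^2}{3x^3}.
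\end{align*}
The mean value inequality on discs of radius $1$ gives
\[
|D(z)|\le\Delta e^{-(x-40)/4}\qquad(x\ge40,\ |\Im z|\le3x/4).
\]

We first work on the real axis. Put $\beta=0.159>40^{-1/2}$ and $\mathcal E(x)=\exp(-\int_{40}^x\Pi)$. Then $\mathcal E(x)\ge e^{-\beta(x-40)}$ and $(A/\mathcal E)'=D/\mathcal E$. Therefore
\[
|A(x)/\mathcal E(x)-B|\le\frac\Delta{1/4-\beta}\le11\Delta\le0.055|B|.
\]
So $A(x)$ has the sign of $B$ for all $x\ge40$. Since $A(x)\to1$, we get $B>0$ and
\begin{equation}\label{eq:real}
A(k)\ge0.945\,e^{-\beta(k-40)}B.
\end{equation}

Now let $z=k(1+is)$ with $|s|\le3/4$, and put $\xi(s)=-\int_k^z\Pi$. By Taylor's formula, $\xi(s)=-iks\Pi(k)+\xi_2(s)$, where
\[
|\xi_2(s)|\le\sqrt k\int_0^{|s|}(|s|-s')\Big(\frac{7+16s'^2}3\Big)^{1/2}ds'
\le\frac{\sqrt k\,s^2}2\Big(\frac73+\frac{8s^2}9\Big)^{1/2}\le0.134\,y^2.
\]
The linear term of $\xi$ is purely imaginary. By \eqref{eq:laplace} with $u=\Pi(k)$, and since $|\Pi(k)|\le k^{-1/2}<\beta$,
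\[
\int_{\mathbb R}e^{-iks\Pi(k)}d\mu_k(s)=e^{k\Pi(k)}(1-\Pi(k))^k\ge\exp\Big(-\frac1{2(1-\beta)}\Big)>0.551.
\]
By \eqref{eq:mu1},
\[
\int_{|s|\le3/4}|e^{\xi_2(s)}-1|\,|d\mu_k|\le1.003\big(0.524^{-1/2}-0.792^{-1/2}\big)<0.26.
\]
The logarithmic derivative of $\gamma$ is $O(1/\cL)$ for $|z|\le25\cL$ and $\Re z\ge0$. So $\gamma(z)/\gamma(k)=1+O(|y|\cL^{-1/2})$. Together with \eqref{eq:mu2}, these estimates give
\begin{equation}\label{eq:phase}
\Re\int_{|s|\le3/4}\gamma(z)e^{\xi(s)}d\mu_k(s)\ge0.28\,\gamma(k).
\end{equation}

Integrating the equation $A'+\Pi A=D$ from $k$ to $z$ gives
\[
|A(z)-A(k)e^{\xi(s)}|\le\sqrt k\,|y|\,e^{0.268y^2}\,\Delta e^{-(k-40)/4}.
\]
By \eqref{eq:mu1}, the integral of the right side against $|\gamma(z)\,d\mu_k|$ is at most
\[
\gamma(k)\,\frac{1.003}{0.128\sqrt{2\pi}}\sqrt k\,\Delta e^{-(k-40)/4}\le20\,\gamma(k)\Delta e^{-\beta(k-40)}.
\]
Combining this with \eqref{eq:real} and \eqref{eq:phase}, we obtain
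\[
C_k\ge(0.28\cdot0.945-0.1)\,\gamma(k)e^{-\beta(k-40)}B.
\]
Finally $0.28\cdot0.945-0.1>0.164$ and $\gamma(k)\ge(1+o(1))e^{-(k-40)/1000}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:high}]
Let $\cB$ be the set on which $H>1$, or $\Delta\ge|B|/200$, or $U>|B|/10$. Then
\[
B^2\one_\cB\le B^2H^2+(200\Delta)^2+(10U)^2.
\]
By lemma \ref{lem:HDU}, $80\lnorm{B\one_\cB}^2\le0.0374+0.0025+0.000025<1/25$. Outside $\cB$, lemma \ref{lem:ode} applies, and $|I_k-C_k|\le0.1\,e^{-0.16(k-40)}B$.
\end{proof}

\section{The derivatives of low order}\label{sec:low}

Let $F$ be holomorphic near the closed unit disc and real on the real axis. Write
\[
F(\zeta)=a+b\zeta+(\zeta^2-1)G(\zeta)
\]
with $G$ holomorphic, and define the quadratic form
\[
\cQ(F)=F(1)F(-1)-\frac1{2\pi}\int_0^{2\pi}|G(e^{i\phi})|^2d\phi.
\]

\begin{lemma}\label{lem:cone}
For every $\zeta\in[-1,1]$ we have $\cQ(F)\le F(\zeta)\big(F(1)+F(-1)\big)$.
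\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the mean of $|G|^2$ on the circle. Suppose first that $F(\zeta)=0$. We claim that $F(1)F(-1)\le\mathfrak g$. This is clear if $\zeta=\pm1$. Otherwise, Cauchy's inequality for the power series of $G$ gives $(1-\zeta^2)G(\zeta)^2\le\mathfrak g$. Hence
\[
(1-\zeta^2)(a^2-b^2)=(a+b\zeta)^2-(a\zeta+b)^2\le(1-\zeta^2)^2G(\zeta)^2\le(1-\zeta^2)\mathfrak g.
\]
Since $a^2-b^2=F(1)F(-1)$, the claim follows.

In general, apply the claim to $F-F(\zeta)$, which has the same $G$. This gives
\[
\cQ(F)\le F(\zeta)\big(F(1)+F(-1)\big)-F(\zeta)^2.\qedhere
\]
\end{proof}

We apply this to a function that interpolates $I_2,\dots,I_{40}$. Put
\begin{gather*}
r=\frac{9-\sqrt5}{9+\sqrt5},\qquad\varrho=r^2=0.36238\ldots,\qquad
\alpha(\zeta)=\frac{9\sqrt5}2\cdot\frac{1+r\zeta}{1-r\zeta},\\
w_\zeta(u)=\frac{\big(9\sqrt5(1-\varrho)\big)^{1/2}}{1-r\zeta}(1-u)^{\alpha(\zeta)-1/2},\qquad F(\zeta)=S[w_\zeta\,\omega].
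\end{gather*}
Then $w_1=9(1-u)^{40}$ and $w_{-1}=\sqrt5(1-u)^2$. For each $2\le k\le40$ there is a $\zeta_k\in[-1,1]$ with $\alpha(\zeta_k)=k+1/2$. The value $F(\zeta_k)$ is $I_k$ times a constant in $[\sqrt5,9]$.

\begin{proposition}\label{prop:trace}
If $\eta$ is small enough, then
\[
\lim\E(M^2\cQ(F))>0.315,\qquad\lnorm{F(\pm1)}\le1,\qquad\lnorm{F(1)-\sqrt{80}\,B}<0.039.
\]
For fixed $\theta$, the limit as $X\to\infty$ in the first assertion does not depend on $f$ or $\cD$.
\end{proposition}

\begin{proof}
By \eqref{eq:iso} and polarization, all three limits are computed in $L^2[0,1]$. As $\eta\to0$ we may drop $\omega$, by dominated convergence. Direct integration gives
\[
\int_0^1w_\zeta\overline{w_{\zeta'}}\,du=\frac{1-\varrho}{1-\varrho\zeta\overline{\zeta'}}.
\]
So $w_{\pm1}$ have norm $1$. The Taylor coefficients of $w_\zeta$ in $\zeta$ are orthogonal, with squared norms $(1-\varrho)\varrho^j$.

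For the monomial $\zeta^j$, the corresponding $G$ is a sum of $\lfloor j/2\rfloor$ distinct monomials. The limiting mean of $\cQ(F)$ is therefore
\[
\frac{1-\varrho}{1+\varrho}-(1-\varrho)\sum_{j\ge0}\lfloor j/2\rfloor\varrho^j=\frac{1-2\varrho}{1-\varrho^2}=0.3168\ldots
\]

For the last assertion, use $0\le e^{-40u}-(1-u)_+^{40}\le40u^2e^{-40u}$. The distance from $w_1$ to $\sqrt{80}\,\psi(u)e^{-40u}$ is at most
\[
\frac{9-\sqrt{80}}9+\frac{40\sqrt{24}}{80^2}+e^{-12.8}<0.037.\qedhere
\]
\end{proof}

\section{Proof of theorem \ref{thm:main}}\label{sec:proof}

Put $\eta_1=\eta^{1/6}$. Let $\cB'$ be the union of $\cB$ with the sets where $\cT>\eta_1|B|$ and where $|MB|<10^{-3}$. By theorem \ref{thm:high} and proposition \ref{prop:edge},
\[
80\lnorm{B\one_{\cB'}}^2\le0.04+O(\eta_1)+8\cdot10^{-5},
\]
with an absolute constant. We fix $\eta$ small and then $\theta$ small, both absolute. For all $f$ and $\cD$ and all large $X$, we then have
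\begin{equation}\label{eq:numbers}
\begin{gathered}
\E(M^2\cQ(F))\ge0.31,\qquad\|F(\pm1)\|\le1.01,\\
\|F(1)-\sqrt{80}\,B\|\le0.04,\qquad\sqrt{80}\,\|B\one_{\cB'}\|\le0.21.
\end{gathered}
\end{equation}
Let $\cG$ be the set of $d\notin\cB'$ such that
\[
J_k^*>2^{-k}\eta_1B\qquad\text{for all }2\le k\le20\cL.
\]
We show that $\cG$ has probability bounded below.

Suppose that $d\notin\cB'\cup\cG$. Since $|J_k^*-I_k|\le2^{-k}\eta_1B$, some $k$ satisfies $I_k\le2^{1-k}\eta_1B$. By theorem \ref{thm:high}, this $k$ is less than $40$, and $F(1)=9I_{40}>0$. If $\cQ(F)>0$, then $F(-1)>0$ as well. Lemma \ref{lem:cone} at $\zeta_k$ now shows that, whatever the sign of $\cQ(F)$,
\[
\cQ(F)\le9\eta_1B\,\big(|F(1)|+|F(-1)|\big).
\]
These $d$ therefore contribute at most $O(\eta_1)$ to $\E(M^2\cQ(F))$. We may assume that $\eta$ was chosen to make this at most $0.01$.

On $\cB'\cup\cG$ we use $\cQ(F)\le|F(1)F(-1)|$. By Cauchy's inequality and \eqref{eq:numbers},
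\[
0.31\le0.01+1.01\big(0.04+0.21+\sqrt{80}\,\|B\one_\cG\|\big).
\]
Thus $\sqrt{80}\,\|B\one_\cG\|\ge0.04$, that is, $\E(M^2B^2\one_\cG)\ge2\cdot10^{-5}$. By Cauchy's inequality and \eqref{eq:fourth},
\[
\mathbf P(\cG)\ge c_0:=4\cdot10^{-10}/C(\theta).
\]

The constant $c_0$ does not depend on $Q$, so we may now choose $p_0>2/c_0$. The members of $\cD$ that are not square-free have probability at most
\[
\sum_{p>p_0}p^{-2}+o(1)\le c_0/2+o(1).
\]
Remove them from $\cG$, together with the exceptional set in proposition \ref{prop:edge}. For the remaining $d$ and for $2\le k\le20\cL$,
\[
|M|\,|J_k-J_k^*|\le2^{-k}\cL^{-1/20}<2^{-k}\eta_1|M|B<|M|J_k^*.
\]
So $J_k>0$ in this range. By lemma \ref{lem:der}, $J_k>0$ also for $k>20\cL$. By the same lemma, $\Lambda^{(k)}(1/2,f_d)>0$ for every $k\ge2$ with $(-1)^k=\epsilon(f_d)$.

These $d$ have probability at least $c_0/2-o(1)$. Since $\Phi\le1$ and $\int\Phi\ge1/2$, they form a proportion at least $c_0/4-o(1)$ of the square-free $d\in\cD$ with $X\le|d|\le2X$. Summing over dyadic ranges proves the theorem with $c=c_0/4$. \qed

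\end{document}
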